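\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Span}{\operatorname{Span}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{The Ball--Rivoal theorem with powers of $\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\zeta(3)/\pi^3,\zeta(5)/\pi^5,\ldots,\zeta(s)/\pi^s$ span a $\Q$-vector space of dimension at least $2^{(1/2-\varepsilon)\log s/\log\log s}$ for every odd $s\ge s_0(\varepsilon)$.
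The same bound, which exceeds every power of $\log s$, holds when each $\zeta(k)$ is multiplied by any power $\pi^{m_k}$ with $|m_k|\le s\log s$.
We also show that at least $2^{(3/2-\varepsilon)\log s/\log\log s}$ of the numbers $\zeta(k)/\pi^k$ with $k\le s$ are irrational.
Both results follow from a version of the Ball--Rivoal theorem in which the coefficients are polynomials in $\pi$ of degree at most $s$.
The proof combines the box principle, integrals along many parallel half-lines, a Wronskian estimate, and Fel'dman's transcendence measure for $\pi$.
\end{abstract}

\section{Introduction}

By Euler's formula, $\zeta(k)/\pi^k$ is rational for every even $k\ge2$.
Nothing of this kind is expected for odd $k$: the numbers $1,\zeta(3),\zeta(5),\ldots$ should be linearly independent over $\Q(\pi)$.
Most of what is known concerns linear independence over $\Q$.
Ap\'ery \cite{Ap1979} proved that $\zeta(3)$ is irrational, and Fauzan \cite{Fau2026} recently did the same for $\zeta(5)$.
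Rivoal \cite{Riv2000} and Ball--Rivoal \cite{BR2001} showed that $1$ and the odd zeta values up to $\zeta(s)$ span a space of dimension at least $(1-o(1))\log s/(1+\log2)$.
This has been improved twice.

\begin{theorem}[Lai \cite{Lai2024}]\label{thm_Lai}
For every large even integer $s$,
\[
\dim_\Q\Span_\Q\bigl(1,\zeta(3),\zeta(5),\ldots,\zeta(s-1)\bigr)\ge\frac{1.009}{1+\log2}\cdot\log s.
\]
\end{theorem}

A computer calculation in \cite{Lai2024} raises $1.009$ to $1.119$.
The same paper also treats $p$-adic zeta values.

\begin{theorem}[Fischler \cite{Fis2026}]\label{thm_Fis}
For every large odd integer $s$,
\[
\dim_\Q\Span_\Q\bigl(1,\zeta(3),\zeta(5),\ldots,\zeta(s)\bigr)\ge0.21\sqrt{s/\log s}.
\]
\end{theorem}

For the related problem of counting irrational odd zeta values, see \cite{FSZ2019,LY2020,FLSZ2026}.
All these lower bounds would be trivially true if $\zeta(k)/\pi^k$ were rational for every odd $k$, since $\pi$ is transcendental.
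They therefore do not distinguish odd zeta values from even ones.

In this paper we strengthen the Ball--Rivoal theorem in that direction, by allowing polynomials in $\pi$ as coefficients.
Put
\[
\ell(s):=\frac{\log s}{\log\log s}.
\]

\begin{theorem}\label{mainthm}
Let $0<\varepsilon<1/2$ and let $s\ge s_0(\varepsilon)$ be an integer.
Let $S$ be obtained from the set of odd integers in $[3,s]$ by removing at most $2^{(3/2-\varepsilon)\ell(s)}$ elements.
Then
\[
\dim_\Q\Span_\Q\bigl(\pi^j,\ \pi^j\zeta(k)\ :\ 0\le j\le s,\ k\in S\bigr)\ge s\cdot2^{(1/2-\varepsilon)\ell(s)}.
\]
\end{theorem}

An analogue of Euler's formula for odd $k$ would make this dimension at most $2s+1$.
The point of the theorem is thus the unbounded factor after $s$.
It has the following consequences.

\begin{theorem}\label{mainthm2}
Let $0<\varepsilon<1/2$.
\begin{enumerate}
\item[\textup{(1)}] For every odd $s\ge s_0'(\varepsilon)$ and all integers $m_3,m_5,\ldots,m_s$ with $|m_k|\le s\log s$,
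\[
\dim_\Q\Span_\Q\bigl(\pi^{m_3}\zeta(3),\pi^{m_5}\zeta(5),\ldots,\pi^{m_s}\zeta(s)\bigr)\ge2^{(1/2-\varepsilon)\ell(s)}.
\]
In particular,
\[
\dim_\Q\Span_\Q\left(\frac{\zeta(3)}{\pi^3},\frac{\zeta(5)}{\pi^5},\ldots,\frac{\zeta(s)}{\pi^s}\right)\ge2^{(1/2-\varepsilon)\ell(s)}.
\]
\item[\textup{(2)}] Let $\mathbb K\subset\CC$ be a number field.
For $s\ge s_0(\varepsilon,\mathbb K)$, there are at least $2^{(3/2-\varepsilon)\ell(s)}$ odd integers $k\in[3,s]$ with $\zeta(k)/\pi^k\notin\mathbb K$.
\end{enumerate}
\end{theorem}

The choice $m_k=0$ in (1) implies Theorem~\ref{thm_Lai} with any constant in place of $1.009$.
By the functional equation, the choice $m_k=1-k$ gives the same lower bound for $\zeta'(-2),\zeta'(-4),\ldots,\zeta'(1-s)$.

We know of no earlier result in the literature showing that the numbers $\zeta(k)/\pi^k$ span an infinite-dimensional space.
In low weight, Lai \cite{Lai2026} proved that $1,\zeta(3),\zeta(4)$ are linearly independent, so $\zeta(3)/\pi^4$ is irrational.
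The irrationality of $\zeta(k)/\pi^k$ for one odd $k$ is the case of modulus $4$ and weight $k$ of the Chowla--Milnor conjecture \cite{GMR2011}, which concerns one weight at a time.
An appendix of \cite{Li2026} derives that conjecture from an external input, which we have neither examined nor used.

Our results fall short of the expected truth in several ways.
The dimension in Theorem~\ref{mainthm2}(1) should be $(s-1)/2$, and we do not obtain any fixed power of $s$.
The reason is that our gain comes from the number of divisors of an integer not exceeding $s$.
When all $m_k$ vanish, Theorem~\ref{thm_Fis} remains stronger than Theorem~\ref{mainthm2}(1).
Finally, the argument uses the period $2\pi\sqrt{-1}$ of the exponential function and gives nothing for $p$-adic zeta values.

\subsection{Notation}

We write $\ii=\sqrt{-1}$ and
\[
\varpi:=2\pi\ii.
\]
The least common multiple of $1,\ldots,L$ is $D_L$.
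The space of polynomials of degree less than $a$ is $\CC[u]_{<a}$, the coefficient of $u^w$ in $q$ is $[u^w]q$, and $\partial=\mathrm d/\mathrm du$.
The height of a polynomial is the largest modulus of its coefficients.
For $w\ge1$ we put
\[
\eta(w):=\sum_{m\ge1}\frac{(-1)^{m-1}}{m^w}.
\]
Thus $0<\eta(w)\le1$, and $\eta(w)=(1-2^{1-w})\zeta(w)$ for $w\ge2$.

\subsection{An outline of the proof}

Suppose for simplicity that $\zeta(k)/\pi^k$ is rational for all $2\le k\le s$.
Take an odd integer $M$ somewhat smaller than $s$, and a set $\cC$ of $\tau$ divisors of $M$.
With $s$ fixed and $L=8K\to\infty$, consider the numbers
\begin{equation}\label{outline}
\sum_{r=0}^{E-1}\int_0^\infty P_r(u)\,G(u+rM\varpi)\dd u,\qquad G(z)=z^i\,\frac{e^{-(K+1)z/c}}{(1+e^{-z/c})^{k+1}},
\end{equation}
where $c\in\cC$, $0\le i<\lfloor s/2\rfloor$ and $2K\le k<L$.
The $P_r$ are unknown polynomials in $u$ and $e^{-u}$ with coefficients in $\Z[\varpi]$.
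\begin{itemize}
\item Since $c\mid M$, each half-line starts at a point where $e^{-z/c}=1$.
Hence \eqref{outline} involves only $\varpi$ and the numbers $\eta(w)$.
We impose linear equations on the $P_r$ that remove the $\eta(w)$.
What remains is a polynomial in $\varpi$ of degree $O(s)$ with denominator $s^{O(L)}$.
\item For a suitable degree in $e^{-u}$, the solutions of these equations form a space of dimension $\gg s\tau L$, and no nonzero solution makes all the numbers \eqref{outline} vanish.
The logarithm of the number of solutions of degree $O(s)$ in $\varpi$ and height $s^{O(L)}$ is $\gg\tau s^2L^2\log s$.
\item On the union of the half-lines, all the functions $G$ can be approximated within $e^{-\omega}$ by one space of dimension $O(\omega\log s)$, where $\omega$ is of order $sL\log^2s$.
This dimension grows neither with $\tau$ nor with $E$.
\end{itemize}
When $\tau$ exceeds a power of $\log s$, the box principle gives a nonzero solution for which all the numbers \eqref{outline} are smaller than $e^{-\omega}$.
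One of them is nonzero, and this contradicts the transcendence measure for $\pi$.

Several ingredients are borrowed.
Non-explicit auxiliary functions, alternating zeta values, and the fact that denominators grow like $s^{O(L)}$ rather than $e^{sL}$ come from Fischler \cite{Fis2026}.
A box argument on moments close to ours is in \cite[Lemma~3.1]{Li2026}.
Divisors of a product of small primes were used by Fischler, Sprang and Zudilin \cite{FSZ2019}, following \cite{Zud2018,Spr2018}, to eliminate zeta values.
Here they serve instead to multiply the number of linear forms.
The Wronskian count follows the approach to Shidlovsky's lemma through Fuchs' relation, initiated by Chudnovsky (see \cite{BB1985,Fis2018}).
The choice of a subspace of least slope is modelled on \cite{PW1988}.
Translation by multiples of $\varpi$ is classical in transcendence measures for $\pi$.

\subsection{Structure of the paper}

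Section~\ref{Sect_tools} collects three tools.
Section~\ref{Sect_setup} states the key proposition and constructs the linear forms.
Sections~\ref{Sect_arith}, \ref{Sect_arch} and~\ref{Sect_nonv} treat their arithmetic, their size and their nonvanishing.
The proofs are completed in Section~\ref{Sect_proof}.

\section{Diophantine tools}\label{Sect_tools}

The following measure takes the place of a linear independence criterion.
A version with an explicit constant is \cite[Theorem~2]{NW1996}.

\begin{theorem}[Fel'dman \cite{Fel1960}]
There is an absolute constant $\kappa_0\ge1$ with the following property.
If $A\in\Z[X]$ is nonzero, of degree at most $N$ and height at most $H$, where $N,H\ge3$, then
\[
|A(\pi)|\ge\exp\bigl(-\kappa_0N\log N\,(\log H+N\log N)\bigr).
\]
\end{theorem}

Write $A(2\ii X)=A_1(X)+\ii A_2(X)$ with $A_1,A_2\in\Z[X]$.
These two polynomials have height at most $2^NH$ and are not both zero.
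Hence, under the same hypotheses,
\begin{equation}\label{measure}
|A(\varpi)|\ge\exp\bigl(-2\kappa_0N\log N\,(\log H+N\log N)\bigr).
\end{equation}

\begin{lemma}\label{lem_module}
Let $x_1,\ldots,x_m\in\CC$, and let $D$ be the dimension of the $\Q$-span of the numbers $\varpi^jx_w$ with $0\le j\le s$ and $1\le w\le m$.
There exist $\theta_1,\ldots,\theta_d\in\CC$, integers $t_1,\ldots,t_d\ge0$ and polynomials $\rho_{w,h}\in\Q[X]$ of degree at most $t_h$ such that
\[
x_w=\sum_{h=1}^d\rho_{w,h}(\varpi)\,\theta_h\quad(1\le w\le m),\qquad\sum_{h=1}^d(t_h+s+1)\le D.
\]
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the space of tuples $(A_w)\in\Q[X]^m$ of degree at most $s$ with $\sum_wA_w(\varpi)x_w=0$.
Its dimension is $m(s+1)-D$.
On $\mathbb P^1_\Q$, let $\mathcal K\subset\mathcal O^m$ be the subbundle whose generic fibre is the $\Q(X)$-span of $\mathcal R$.
Every vector bundle on $\mathbb P^1_\Q$ is a sum of line bundles \cite{HM1982}.
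So $\mathcal O^m/\mathcal K\cong\bigoplus_{h=1}^d\mathcal O(t_h)$ with $t_h\ge0$, and the quotient map is given by polynomials $\rho_{w,h}$ of degree at most $t_h$.

The bundle $\mathcal K(s)$ is generically spanned by $\mathcal R\subset H^0(\mathcal K(s))$.
Its summands therefore have nonnegative degree, and $H^1(\mathcal K(s))=0$.
It follows that
\[
\sum_{h=1}^d(t_h+s+1)=m(s+1)-\dim H^0(\mathcal K(s))\le D.
\]

Since $\varpi$ is transcendental, $X\mapsto\varpi$ embeds $\Q(X)$ in $\CC$.
Hence the kernel of the map $\CC^m\to\CC^d$ with matrix $(\rho_{w,h}(\varpi))$ is spanned by the values at $\varpi$ of the elements of $\mathcal R$.
The vector $(x_w)$ annihilates this kernel, so it is a linear combination of the rows of the matrix.
\end{proof}

\begin{lemma}\label{lem_div}
Let $0<\varepsilon<1$.
For all large $s$, there exist an odd positive integer $M$, a positive integer $C$, and a set of $\tau$ divisors of $M$ contained in $[C,2C)$, such that $M\tau^2\le s$ and $\tau\ge2^{(1-\varepsilon)\ell(s)}$.
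\end{lemma}

\begin{proof}
Let $M$ be the product of the odd primes up to $(1-\varepsilon/2)\log s$.
By the prime number theorem, $M=s^{1-\varepsilon/2+o(1)}$, and $M$ has $2^{(1-\varepsilon/2+o(1))\ell(s)}=s^{o(1)}$ divisors.
They lie in $O(\log s)$ intervals $[2^j,2^{j+1})$.
Choose the interval that contains most of them.
\end{proof}

\section{Setup for the proof}\label{Sect_setup}

\subsection{The key proposition}

Let $M$ be an odd positive integer and $C$ a positive integer.
Let $\cC\subset[C,2C)$ be a set of $\tau\ge1$ divisors of $M$, and assume that
\begin{equation}\label{cond_M}
M\tau^2\le s.
\end{equation}
Let $\delta$ be a positive integer, and put
\[
a:=\lfloor s/2\rfloor,\qquad E:=32\,\delta\tau C,\qquad\cA:=\bigl(\CC[u]_{<a}\bigr)^E.
\]
The operator $\partial$ acts on $\cA$ componentwise and is nilpotent.
The \emph{coordinates} of $p=(p^{[0]},\ldots,p^{[E-1]})\in\cA$ are the $aE$ coefficients of its components.
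We say that a linear functional on $\cA$ has \emph{degree at most $t$} if its coefficients in these coordinates are of the form $A(\varpi)$, with $A\in\Z[X]$ of degree at most $t$.

For $g\in\CC[u]_{<a}$ and $p\in\cA$, define
\[
\Theta_g(p):=\sum_{r=0}^{E-1}g(u+rM\varpi)\,p^{[r]}(u)\in\CC[u]_{<s}.
\]
For $c\in\cC$ and $q\in\CC[u]_{<s}$, define
\begin{equation}\label{defi_Z}
Z_c(q):=\sum_{w=0}^{s-1}c^w\,w!\,\eta(w+1)\,[u^w]q.
\end{equation}

\begin{proposition}\label{prop}
Let $s$ exceed a suitable absolute constant.
Let $\lambda_1,\ldots,\lambda_f$ be linear functionals on $\cA$, of degrees at most $d_1,\ldots,d_f\ge0$, where
\begin{equation}\label{cond_lambda}
f\le\delta a\tau,\qquad d_1+\cdots+d_f\le\delta a\tau s.
\end{equation}
Suppose that their $\CC$-span $\cF$ contains $Z_c\circ\Theta_g$ for all $c\in\cC$ and $g\in\CC[u]_{<a}$.
Then $\delta^2\log^5s>\tau$.
\end{proposition}

Until the proposition is proved, we keep its hypotheses and assume for a contradiction that
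\begin{equation}\label{contra}
\delta^2\log^5s\le\tau.
\end{equation}
Since $C\le M$, conditions \eqref{cond_M} and \eqref{contra} give $E\le32s/\log^5s$ and $\delta^2\le\sqrt s$.
In particular, for large $s$,
\begin{equation}\label{E_small}
E\le a/2.
\end{equation}

\subsection{Parameters}

For a subspace $\cB\subset\cA$, let $f(\cB)$ be the dimension of the space of restrictions to $\cB$ of the elements of $\cF$.
Define
\begin{equation}\label{defi_mu}
\mu:=\min_{\cB}\frac{f(\cB)+a\tau/8}{\dim\cB},
\end{equation}
where $\cB$ runs over the nonzero subspaces with $\partial\cB\subset\cB$.
The quotient takes finitely many values, so the minimum is attained and is a positive rational number.
The choice $\cB=\cA$ shows that $\mu\le2\delta\tau/E=1/(16C)$.

Let $L$ tend to infinity through the multiples of $16$ for which $\mu L$ is an integer, and put
\[
K:=L/8,\qquad n:=\mu L,\qquad\omega:=20000\,\kappa_0\,\delta^2sL\log^2s.
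\]
Then $K$ is even, and
\begin{equation}\label{room}
cn\le K\quad(c\in\cC).
\end{equation}
All the data of Proposition~\ref{prop} stay fixed as $L\to\infty$, and the terms $o(L)$ may depend on them.
Constants implied by $\ll$ are absolute.

\subsection{Auxiliary functions}

Our unknown is a tuple $P=(p_0,\ldots,p_{n-1})\in\cA^n$.
We write $\|P\|$ for the largest modulus of its $naE$ coordinates.
Attach to $P$ the entire function with values in $\cA$
\[
\widehat P(\xi):=\sum_{l=0}^{n-1}(-1)^le^{l\xi}\,p_l(u-\xi)=\sum_{l=0}^{n-1}(-1)^le^{\xi(l-\partial)}p_l.
\]
Near $\xi=0$ we have
\[
\widehat P(\xi)=\sum_{\nu\ge0}(e^\xi-1)^\nu\widehat P_\nu,\qquad\widehat P_\nu:=\sum_{l=0}^{n-1}(-1)^l\binom{l-\partial}{\nu}p_l.
\]
We call $P$ \emph{admissible} if
\begin{equation}\label{system}
\lambda_j(\widehat P_\nu)=0\qquad(1\le j\le f,\ 0\le\nu<L).
\end{equation}
Equivalently, $\lambda(\widehat P(\xi))$ vanishes to order at least $L$ at $\xi=0$ for every $\lambda\in\cF$.

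\begin{lemma}\label{lem_rank}
The linear system \eqref{system} has rank at most $naE-a\tau L/8$.
\end{lemma}

\begin{proof}
Let $\cB$ attain the minimum in \eqref{defi_mu}.
If $P\in\cB^n$, then every $\widehat P_\nu$ lies in $\cB$.
So \eqref{system} imposes at most $f(\cB)L$ independent conditions on $\cB^n$.
The solution space therefore has dimension at least $n\dim\cB-f(\cB)L=a\tau L/8$.
\end{proof}

\subsection{Linear forms}

For $g\in\CC[u]_{<a}$, $c\in\cC$ and $k\ge2K$, put
\begin{equation}\label{defi_S}
F_g(u):=\sum_{l=0}^{n-1}e^{-lu}\,\Theta_g(p_l)(u),\qquad
S_{c,k}(g):=\frac1c\int_0^\infty F_g(u)\,\frac{y^{K+1}}{(1+y)^{k+1}}\dd u,
\end{equation}
where $y=e^{-u/c}$.
These quantities are linear in $g$ and in $P$.
By the \emph{linear forms attached to $P$} we mean the numbers
\[
S_{c,k}(u^i)\qquad(c\in\cC,\ 2K\le k<L,\ 0\le i<a).
\]

\section{Arithmetic properties}\label{Sect_arith}

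Define
\[
\Delta_L:=\gcd\bigl(L!,\,D_L^s\bigr).
\]
The next lemma plays the role of \cite[Lemma~2]{Fis2026}.

\begin{lemma}\label{lem_Delta}
Let $B(t)=\sum_\nu b_\nu t^\nu$ be an integer-valued polynomial of degree at most $L$, and put $B_j(t):=\sum_{\nu\ge j}b_\nu t^{\nu-j}$.
For $0\le j\le s$, the polynomial $\Delta_LB_j$ is integer-valued.
In particular $\Delta_Lb_j\in\Z$.
Moreover,
\[
\log\Delta_L\le(1+\log s)L+o(L).
\]
\end{lemma}

\begin{proof}
The polynomial $B$ is a $\Z$-linear combination of the $\binom t\nu$ with $\nu\le L$, so $L!\,B_j\in\Z[t]$.
We also have $B_{j+1}(t)=(B_j(t)-B_j(0))/t$, and $\frac1t\binom t\nu=\frac1\nu\binom{t-1}{\nu-1}$ for $\nu\ge1$.
By induction, $D_L^jB_j$ is integer-valued.
B\'ezout's identity now gives the first assertion.

Each prime $q\le L/s$ contributes at most $s\log L$ to $\log\Delta_L$.
Each prime $q\in(L/s,L]$ contributes at most $L\log q/(q-1)$.
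By the prime number theorem, the sums of these bounds are $L+o(L)$ and $L\log s+o(L)$, respectively.
\end{proof}

\begin{lemma}\label{lem_int}
For $0\le m<k<L$, put $B_{m,k}(t):=\binom{t+k-m-1}{k}$.
There are rational numbers $\sigma_{m,k,w}$ \textup{(}$0\le w<s$\textup{)} with
\[
2^L\Delta_L\,\sigma_{m,k,w}\in\Z,\qquad|\sigma_{m,k,w}|\le sL+1,
\]
such that, for all $c\in\cC$ and $q\in\CC[u]_{<s}$,
\[
\frac1c\int_0^\infty q(u)\,\frac{y^{m+1}}{(1+y)^{k+1}}\dd u=(-1)^mZ_c\bigl(B_{m,k}(c\partial)q\bigr)+\sum_{w=0}^{s-1}c^w\,w!\,\sigma_{m,k,w}\,[u^w]q.
\]
\end{lemma}

\begin{proof}
Write $B=B_{m,k}=\sum_\nu b_\nu t^\nu$.
By linearity and the substitution $u=cv$, it suffices to prove that
\begin{equation}\label{basic_int}
\int_0^\infty\frac{v^w}{w!}\,\frac{e^{-(m+1)v}}{(1+e^{-v})^{k+1}}\dd v=(-1)^m\sum_{\nu=0}^wb_\nu\,\eta(w+1-\nu)+\sigma_{m,k,w}.
\end{equation}
Since $B$ vanishes at $1,\ldots,m$, for $|Y|<1$ we have
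\[
\frac{Y^{m+1}}{(1+Y)^{k+1}}=(-1)^m\sum_{t\ge1}(-1)^{t-1}B(t)Y^t.
\]
Take $Y=Xe^{-v}$ and let $X\to1^-$.
The left side of \eqref{basic_int} is then the limit of
\[
(-1)^m\sum_{t\ge1}(-1)^{t-1}X^t\left(\sum_{\nu=0}^w\frac{b_\nu}{t^{w+1-\nu}}+B_{w+1}(t)\right),
\]
with $B_{w+1}$ as in Lemma~\ref{lem_Delta}.
By Abel's theorem, the sum over $\nu$ gives the first term on the right of \eqref{basic_int}.
By Lemma~\ref{lem_Delta}, $\Delta_LB_{w+1}$ is a $\Z$-linear combination of the $\binom{t-1}j$ with $j<L$.
Also
\[
\sum_{t\ge1}(-1)^{t-1}\binom{t-1}jX^t=\frac{X(-X)^j}{(1+X)^{j+1}}\longrightarrow\frac{(-1)^j}{2^{j+1}}.
\]
This proves \eqref{basic_int} with $2^L\Delta_L\sigma_{m,k,w}\in\Z$.

On $|t|=1$ we have $|B(t)|\le(m+1)!\,(k-m)!/k!\le L$, so $|b_\nu|\le L$.
The integral in \eqref{basic_int} lies in $[0,1]$, and the bound for $\sigma_{m,k,w}$ follows.
\end{proof}

\begin{lemma}\label{lem_forms}
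If $P$ is admissible, then for $c\in\cC$, $2K\le k<L$ and $g\in\CC[u]_{<a}$,
\[
S_{c,k}(g)=\sum_{l=0}^{n-1}\sum_{w=0}^{s-1}c^w\,w!\,\sigma_{K+cl,k,w}\,[u^w]\Theta_g(p_l).
\]
\end{lemma}

\begin{proof}
We have $e^{-lu}=y^{cl}$, and $K+cl<2K\le k$ by \eqref{room}.
Apply Lemma~\ref{lem_int} with $m=K+cl$.
Since $K$ is even and $c$ is odd, $(-1)^m=(-1)^l$.
Moreover $B_{m,k}(c\partial)=V(\partial-l)$, where $V(t):=B_{K,k}(ct)$ does not depend on $l$.
By the Leibniz rule, the terms containing $Z_c$ add up to
\[
\sum_{l}(-1)^lZ_c\bigl(V(\partial-l)\Theta_g(p_l)\bigr)=\sum_{j\ge0}\frac1{j!}\,\bigl(Z_c\circ\Theta_{g^{(j)}}\bigr)\left(\sum_l(-1)^lV^{(j)}(\partial-l)p_l\right).
\]
As $\deg V=k$, each inner sum is a linear combination of $\widehat P_0,\ldots,\widehat P_k$.
Since $Z_c\circ\Theta_{g^{(j)}}\in\cF$ and $k<L$, the expression vanishes.
\end{proof}

We now restrict the coordinates of $P$.
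Put
\[
T:=16\,\delta s,\qquad Q:=s^{128\delta L}.
\]
We call $P$ \emph{integral} if each of its coordinates is of the form $\sum_{j<T}x_j\varpi^j$, with $x_j\in\Z$ and $|x_j|<Q$.

\begin{lemma}\label{lem_gap}
Let $L$ be large, and let $P$ be integral and admissible.
Then each linear form attached to $P$ is either zero or of modulus at least $e^{-\omega}$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem_int} and~\ref{lem_forms}, we have $2^L\Delta_LS_{c,k}(u^i)=A(\varpi)$ for some $A\in\Z[X]$.
The degree of $A$ is less than $T+a$, hence less than $N:=17\delta s\le s^2$.
Its height is at most $Q\,2^L\Delta_Le^{o(L)}\le Q^2$.
If $A\ne0$, then \eqref{measure} gives
\[
-\log|A(\varpi)|\le2\kappa_0\cdot17\delta s\cdot2\log s\cdot256\delta L\log s+o(L)=17408\,\kappa_0\delta^2sL\log^2s+o(L).
\]
Since $\log(2^L\Delta_L)\le2L\log s$ for large $L$, the lemma follows.
\end{proof}

\section{Archimedean estimates}\label{Sect_arch}

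There are $6a\tau K$ linear forms attached to $P$.
We show that, up to a small error, they are controlled by far fewer moments.

\begin{lemma}\label{lem_moments}
For large $L$, there exist linear functionals $I_1,\ldots,I_J$ on $\cA^n$, with $J\ll\omega\log s$, such that $|I_j(P)|\le e^{o(L)}\|P\|$ and every linear form attached to $P$ satisfies
\[
|S_{c,k}(u^i)|\le e^{2\omega}\max_j|I_j(P)|+e^{-3\omega}\|P\|.
\]
\end{lemma}

\begin{proof}
Put
\[
P_r(u):=\sum_{l=0}^{n-1}e^{-lu}p_l^{[r]}(u),\qquad G(z):=z^i\,\frac{e^{-(K+1)z/c}}{(1+e^{-z/c})^{k+1}}.
\]
Since $c\mid M$, definition \eqref{defi_S} reads
\begin{equation}\label{rays}
S_{c,k}(u^i)=\frac1c\sum_{r=0}^{E-1}\int_0^\infty P_r(u)\,G(u+rM\varpi)\dd u.
\end{equation}
For $u\ge0$ we have $|P_r(u)|\le na(1+u)^a\|P\|$.

Let
\[
\rho:=2\pi EM=64\pi\delta\tau CM.
\]
The points $z=u+rM\varpi$ in \eqref{rays} satisfy $0\le\operatorname{Im}z\le\rho$.
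Let $h_0$ be the least nonnegative integer with $2^{h_0}\rho\ge128\,C\omega/L$.
It does not depend on $L$.
Since $\rho\ge128\,C$ and $\omega/L\le s^2$, we have $h_0\ll\log s$.
Cut $[0,2^{h_0}\rho]$ into the intervals
\[
U_0=[0,\rho],\qquad U_h=[2^{h-1}\rho,2^h\rho]\quad(1\le h\le h_0).
\]
We claim that, for $z=u+rM\varpi$ with $u\in U_h$ and $0\le r<E$,
\begin{equation}\label{expansion}
G(z)=\sum_{j\ge0}\gamma_{h,j}\,\phi_{h,j}(z),\qquad|\gamma_{h,j}|\le2^{-j}e^\omega,\qquad|\phi_{h,j}(z)|\le1.
\end{equation}
Here the functions $\phi_{h,j}$ do not depend on $(c,k,i)$, and the constants $\gamma_{h,j}$ do not depend on $(u,r)$.

Suppose first that $h=0$, so $|z|\le2\rho$.
Put $\Pi(z):=\prod_{c'\in\cC}(1+e^{-z/c'})^L$.
On the half-lines, $\Pi(z)$ is real and at least $1$.
Since $K\le k<L$, the function $G\Pi$ is entire, and on $|z|=4\rho$ it is bounded by
\[
(4\rho)^a\bigl(2e^{4\rho/C}\bigr)^{\tau L}\le\exp\bigl(806\,\delta\tau^2ML+o(L)\bigr)\le e^\omega.
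\]
The last step uses \eqref{cond_M}.
Cauchy's inequalities give \eqref{expansion} with $\phi_{0,j}(z)=(z/(2\rho))^j/\Pi(z)$.

Suppose next that $h\ge1$.
Put $\rho_h=2^{h-1}\rho$ and $z_h=(3+\ii)\rho_h/2$.
The points under consideration satisfy $|z-z_h|\le\rho_h/\sqrt2$.
On the disc $|z-z_h|\le\sqrt2\,\rho_h$ we have $\operatorname{Re}z\ge\rho_h/12$, so $|e^{-z/c}|\le e^{-\rho/(24C)}<1/2$.
There $G$ is holomorphic and $|G|\le(3\rho_h)^a2^L\le e^\omega$.
This gives \eqref{expansion} with $\phi_{h,j}(z)=(\sqrt2\,(z-z_h)/\rho_h)^j$.

We take for $I_1,\ldots,I_J$ the functionals
\[
P\longmapsto\sum_{r=0}^{E-1}\int_{U_h}P_r(u)\,\phi_{h,j}(u+rM\varpi)\dd u\qquad(0\le h\le h_0,\ 0\le j<8\omega).
\]
Their number and their size are as stated.
Insert \eqref{expansion} into \eqref{rays}.
The terms with $j<8\omega$ contribute at most $2(h_0+1)e^\omega\max_j|I_j(P)|$.
Those with $j\ge8\omega$ contribute at most $2^{-8\omega}e^{\omega+o(L)}\|P\|$.
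Finally, on the half-lines we have $|G(z)|\le(1+|z|)^ae^{-Lu/(16C)}$.
So the range $u\ge2^{h_0}\rho$ contributes at most $e^{-8\omega+o(L)}\|P\|$.
Adding the three bounds proves the lemma.
\end{proof}

\section{Nonvanishing}\label{Sect_nonv}

\begin{lemma}\label{lem_nonv}
Let $L$ be large.
If $P\in\cA^n$ is admissible and nonzero, then some linear form attached to $P$ is nonzero.
\end{lemma}

\begin{proof}
Suppose that they all vanish.
Then
\begin{equation}\label{allzero}
S_{c,k}(g)=0\qquad(c\in\cC,\ 2K\le k<L,\ g\in\CC[u]_{<a}).
\end{equation}
We construct a space of functions whose Wronskian vanishes to too high an order at $\xi=0$.

\medskip
\emph{Step 1: entire functions.}
Let $\cB\subset\cA$ be the span of the values of $\widehat P$, and put $b=\dim\cB$.
The functions $\xi^je^{l\xi}$ are linearly independent, so $\cB$ is the span of the $\partial^jp_l$.
Thus $\cB\ne0$ and $\partial\cB\subset\cB$.
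By \eqref{defi_mu},
\begin{equation}\label{slope}
bn=b\mu L\le\bigl(f(\cB)+a\tau/8\bigr)L.
\end{equation}

Let $\cS_0$ be the space of functions $\lambda(\widehat P(\xi))$, where $\lambda$ runs over all linear functionals on $\cA$.
It is isomorphic to the dual of $\cB$.
It is stable under $\xi\mapsto\xi+\varpi$, because $\widehat P(\xi+\varpi)=e^{-\varpi\partial}\widehat P(\xi)$.
Since $P$ is admissible, $\cS_0$ has a subspace of dimension $f(\cB)$ whose elements vanish to order at least $L$ at $0$.

\medskip
\emph{Step 2: remainders.}
Let $c\in\cC$ and $g\in\CC[u]_{<a}$.
Write $g_\xi(u)=g(u+\xi)$, $z=e^{\xi/c}$ and $y=e^{-u/c}$.
The function
\[
R_{c,g}(\xi):=\int_0^\infty F_{g_\xi}(u)\left(\frac{y(1-z)^2}{z(1+y)^2}\right)^K\frac{y}{y+z}\dd u
\]
is holomorphic on the union of the half-plane $\operatorname{Re}\xi>0$ and the disc $|\xi|<1$.
Near $\xi=0$, a geometric series gives
\[
R_{c,g}(\xi)=c\,z^{-K}\sum_{k\ge2K}S_{c,k}(g_\xi)\,(1-z)^k.
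\]
By \eqref{allzero}, $R_{c,g}$ vanishes to order at least $L$ at $0$.
The definition also shows that
\begin{equation}\label{period}
R_{c,g}(\xi+c\varpi)=R_{c,g_{c\varpi}}(\xi)\qquad(\operatorname{Re}\xi>0).
\end{equation}

For $0\le l<n$ we have
\[
y^{cl}\left(\frac{y(1-z)^2}{z(1+y)^2}\right)^K=(-z)^{cl}+\frac{y^{K+cl}(1-z)^{2K}-(-z)^{cl}z^K(1+y)^{2K}}{z^K(1+y)^{2K}}.
\]
The last numerator has degree at most $2K$ in $z$, by \eqref{room}.
It is divisible by $y+z$, because $K$ is even.
Also $(-z)^{cl}=(-1)^le^{l\xi}$ and $y/(y+z)=1/(1+e^{(u+\xi)/c})$.
Substituting $v=u+\xi$ in the part that comes from $(-z)^{cl}$, we obtain
\begin{equation}\label{decomp}
R_{c,g}(\xi)=\Lambda_\xi\bigl(\widehat P(\xi)\bigr)+\sum_{|m|\le K}q_m(\xi)\,e^{m\xi/c},\qquad\Lambda_\xi(p):=\int_\xi^{\xi+\infty}\frac{\Theta_g(p)(v)}{1+e^{v/c}}\dd v,
\end{equation}
with polynomials $q_m$.

For fixed $p$, the function $\xi\mapsto\Lambda_\xi(p)$ is a primitive of $-\Theta_g(p)(\xi)/(1+e^{\xi/c})$.
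The latter has at most simple poles, at the odd multiples of $c\pi\ii$.
These points belong to $\Sigma:=\pi\ii+\varpi\Z$, since $c$ is odd.
So \eqref{decomp} has the following consequences.
\begin{enumerate}
\item[(a)] The function $R_{c,g}$ continues analytically along every path in $\CC\setminus\Sigma$.
Continuation along a loop adds a constant functional to $\Lambda_\xi$, and hence adds an element of $\cS_0$ to $R_{c,g}$.
\item[(b)] Near an odd multiple $\xi_0$ of $c\pi\ii$, every branch of $R_{c,g}$ is the sum of a holomorphic function and
\[
c\,\Theta_g\bigl(\widehat P(\xi)\bigr)(\xi_0)\cdot\log(\xi-\xi_0).
\]
At all other points, every branch is holomorphic.
\item[(c)] On a half-strip where $|\operatorname{Re}\xi|\ge1$ and $\operatorname{Im}\xi$ is bounded, every branch of $R_{c,g}$ is bounded by a polynomial in $|\xi|$ times $\exp(K|\operatorname{Re}\xi|/c)$.
Here we use $n\le K/c$.
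\end{enumerate}
On the same half-strips, an element of $\cS_0$ is bounded by a polynomial in $|\xi|$ times $\exp(n\max\{\operatorname{Re}\xi,0\})$.
By Cauchy's inequalities, derivatives satisfy bounds of the same form for $|\operatorname{Re}\xi|\ge2$.

\medskip
\emph{Step 3: independence.}
We claim that the $(a-E)\tau$ functions $R_{c,u^i}$, with $c\in\cC$ and $E\le i<a$, are linearly independent modulo $\cS_0$.
Suppose that $\sum_cR_{c,g_c}\in\cS_0$, where each $g_c\in\CC[u]_{<a}$ is divisible by $u^E$.

Fix $c$, and let $\xi_0=mc\pi\ii$ with $m$ coprime to $2M$.
If $c'\in\cC$ divides $mc$, then $c'\mid c$.
This forces $c'=c$, because $\cC\subset[C,2C)$.
Thus every other term of the sum is holomorphic at $\xi_0$, and (b) gives $\Theta_{g_c}(\widehat P(\xi))(\xi_0)=0$ for all $\xi$.
There are infinitely many such $\xi_0$, so $\Theta_{g_c}$ vanishes on $\cB$.

Since $\partial$ is nilpotent and preserves $\cB\ne0$, the space $\cB$ contains a nonzero tuple of constants $(\beta_0,\ldots,\beta_{E-1})$.
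Therefore
\[
\left(\sum_{r=0}^{E-1}\beta_r\,e^{rM\varpi\partial}\right)g_c=0.
\]
By Vandermonde's determinant, the power series $\sum_r\beta_re^{rM\varpi t}$ has order less than $E$ at $t=0$.
Hence $\partial^{E-1}g_c=0$.
As $u^E$ divides $g_c$, we get $g_c=0$.
This proves the claim.

\medskip
\emph{Step 4: the Wronskian.}
On $\operatorname{Re}\xi>0$, let $\cS$ be the span of $\cS_0$ and the functions
\begin{equation}\label{translates}
R_{c,u^i}(\xi+\nu\varpi)\qquad(c\in\cC,\ 0\le i<a,\ 0\le\nu<c).
\end{equation}
Its dimension $N$ is at most $aE+2aC\tau$, a bound independent of $L$ and $P$.
Complete a basis of $\cS_0$ to a basis of $\cS$ by functions from \eqref{translates}.
Let $W\ne0$ be the Wronskian of this basis.

By (a) and the stability of $\cS_0$ under $\xi\mapsto\xi+\varpi$, the function $W$ extends to a single-valued holomorphic function on $\CC\setminus\Sigma$.
By (b), it has poles of order at most $N^2$ on $\Sigma$.
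By \eqref{period}, the space $\cS$ is stable under $\xi\mapsto\xi+\varpi$, so $W(\xi+\varpi)$ is a nonzero constant multiple of $W(\xi)$.
We can therefore write
\[
(1+e^\xi)^{N^2}W(\xi)=e^{\gamma\xi}\,W_0(e^\xi),
\]
with $\gamma\in\CC$ and $W_0$ holomorphic on $\CC\setminus\{0\}$.

For each $c$, at most $ac$ elements of the basis come from \eqref{translates}.
By (c), the exponential rate of growth of $W$ is at most $bn+a\tau K$ as $\operatorname{Re}\xi\to+\infty$, and at most $a\tau K$ as $\operatorname{Re}\xi\to-\infty$.
So $W_0$ is a Laurent polynomial whose exponents lie in an interval of length $bn+2a\tau K+N^2$.
Consequently,
\begin{equation}\label{ord_up}
\operatorname{ord}_{\xi=0}W\le bn+2a\tau K+N^2.
\end{equation}

On the other hand, every element of $\cS$ is holomorphic at $0$.
By Steps 1--3, the space $\cS$ contains $f(\cB)+(a-E)\tau$ linearly independent functions that vanish there to order at least $L$.
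Computing the Wronskian in a basis that includes them, we find
\begin{equation}\label{ord_low}
\operatorname{ord}_{\xi=0}W\ge\bigl(f(\cB)+(a-E)\tau\bigr)L-N^2.
\end{equation}
Combine \eqref{slope}, \eqref{ord_up} and \eqref{ord_low}, and use \eqref{E_small} and $K=L/8$.
The terms $f(\cB)L$ cancel, and
\[
\left(\frac12-\frac18-\frac14\right)a\tau L\le2N^2.
\]
This is false for large $L$.
\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{mainthm2}}\label{Sect_proof}

\begin{proof}[Proof of Proposition \textup{\ref{prop}}]
Let $L$ be large.
Let $\mathcal P$ be the set of $P\in\cA^n$ whose coordinates are of the form $\sum_{j<T}x_j\varpi^j$ with integers $0\le x_j<Q$.
Since $\varpi$ is transcendental, $\mathcal P$ has $Q^{TnaE}$ elements.
They satisfy $\|P\|\le Qe^{o(L)}\le e^{\omega/3}$.
We sort them into boxes in two ways.

\medskip
\emph{First sorting.}
Choose a maximal linearly independent subfamily of the functionals $P\mapsto\lambda_j(\widehat P_\nu)$ in \eqref{system}.
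For $l<n$ and $\nu<L$, the polynomial $\binom{l-t}\nu$ is integer-valued, and its coefficients are bounded by $\binom{l+\nu}\nu\le4^L$.
By Lemma~\ref{lem_Delta}, for $P\in\mathcal P$ the number $\Delta_L\lambda_j(\widehat P_\nu)$ is a polynomial in $\varpi$ of degree less than $T+d_j$, with integer coefficients bounded by $Q\,4^L\Delta_Le^{o(L)}$.
Each of these coefficients thus takes at most $Qs^{2L}$ values.
We record all the coefficients for the chosen subfamily, and call their number $N_1$.

By \eqref{cond_lambda}, we have $L\sum_jd_j\le Ta\tau L/16$.
Lemma~\ref{lem_rank} and the bound $f\le\delta a\tau$ then give, respectively,
\[
N_1\le TnaE-\frac{Ta\tau L}{16},\qquad N_1\le2T\delta a\tau L.
\]
It follows that
\begin{equation}\label{budget}
\log\frac{Q^{TnaE}}{(Qs^{2L})^{N_1}}\ge\frac{Ta\tau L}{16}\log Q-4T\delta a\tau L^2\log s=64\,\delta^2sa\tau L^2\log s.
\end{equation}

\medskip
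\emph{Second sorting.}
Let $I_1,\ldots,I_J$ be as in Lemma~\ref{lem_moments}.
On $\mathcal P$ they are bounded by $e^{\omega/2}$.
We record the real and imaginary parts of each $I_j(P)$ in intervals of length $e^{-4\omega}$.
This gives at most $e^{10\omega J}$ possibilities.
By \eqref{contra},
\[
10\,\omega J\ll\omega^2\log s\ll\delta^4s^2L^2\log^5s\le\delta^2s^2\tau L^2.
\]
Once $s$ exceeds an absolute constant, $10\,\omega J$ is therefore smaller than the right side of \eqref{budget}.

\medskip
So two distinct elements of $\mathcal P$ have the same records.
Their difference $P$ is nonzero, integral and admissible, and $|I_j(P)|\le2e^{-4\omega}$ for all $j$.
By Lemma~\ref{lem_moments}, every linear form attached to $P$ has modulus at most
\[
2e^{-2\omega}+2e^{-8\omega/3}<e^{-\omega}.
\]
By Lemma~\ref{lem_gap}, they all vanish.
This contradicts Lemma~\ref{lem_nonv}, so \eqref{contra} is false.
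\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{mainthm}}]
Let $D^*$ be the dimension in the theorem.
Apply Lemma~\ref{lem_module} to the numbers $1$ and $\zeta(k)$, $k\in S$.
Since $\varpi^j\in\Q\pi^j\cup\ii\,\Q\pi^j$, the dimension $D$ in that lemma satisfies $D\le2D^*$.

Let $I$ be the set of odd integers in $[1,s]$ that are not in $S$.
For $w\in S$ we have $\eta(w)\in\Q\,\zeta(w)$.
For even $w$, Euler's formula gives $\eta(w)\in\Q\,\varpi^w$.
After dividing the $\theta_h$ by a common integer, we can therefore write
\[
\eta(w)=\sum_{h=1}^dA_{w,h}(\varpi)\,\theta_h\qquad(1\le w\le s,\ w\notin I),
\]
with $A_{w,h}\in\Z[X]$ of degree at most $t_h+s$.

Choose $M$, $C$ and $\cC$ by Lemma~\ref{lem_div}, with $\tau\ge2^{(1-\varepsilon/2)\ell(s)}$.
Put
\[
\delta:=\left\lceil\frac{2D}s+\frac{|I|}\tau\right\rceil,
\]
and define $\cA$ as in Section~\ref{Sect_setup}.
For $0\le i<a$, consider the following functionals on $\cA$:
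\begin{align*}
p&\longmapsto\sum_{\substack{1\le w\le s\\ w\notin I}}c^{w-1}(w-1)!\,A_{w,h}(\varpi)\,[u^{w-1}]\Theta_{u^i}(p)&&(c\in\cC,\ 1\le h\le d),\\
p&\longmapsto[u^{w-1}]\Theta_{u^i}(p)&&(w\in I).
\end{align*}
By \eqref{defi_Z}, their span contains every $Z_c\circ\Theta_g$.
Since $d\le D/s$, their number is $a\tau d+a|I|\le\delta a\tau$.
Those of the first kind have degree at most $t_h+2s$, and those of the second kind have degree at most $s$.
These bounds add up to at most $2a\tau D+a|I|s\le\delta a\tau s$.

Proposition~\ref{prop} now gives
\[
\frac{4D^*}s+\frac{|I|}\tau+1\ge\delta>\frac{\sqrt\tau}{\log^{5/2}s}\ge2^{(1/2-\varepsilon/3)\ell(s)}
\]
for large $s$.
By the hypothesis on $S$, we have $|I|/\tau\le1+2^{(1/2-\varepsilon/2)\ell(s)}$.
Hence $D^*\ge s\cdot2^{(1/2-\varepsilon)\ell(s)}$ for $s\ge s_0(\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{mainthm2}}]
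(1) Let $\theta_1,\ldots,\theta_d$ be a basis of the span of the numbers $\pi^{m_k}\zeta(k)$, and let $S$ consist of all odd integers in $[3,s]$.
The space in Theorem~\ref{mainthm} is contained in the span of the numbers $\pi^j$ and $\pi^j\theta_h$ with $-s\log s\le j\le s+s\log s$.
Applying that theorem with $\varepsilon/2$, we obtain
\[
(d+1)\cdot3s\log s\ge s\cdot2^{(1/2-\varepsilon/2)\ell(s)}.
\]
This gives the stated bound for large $s$.

(2) Let $S$ be the set of odd $k\in[3,s]$ with $\zeta(k)/\pi^k\in\mathbb K$.
The space in Theorem~\ref{mainthm} is then contained in $\sum_{j=0}^{2s}\mathbb K\pi^j$, so its dimension is at most $(2s+1)[\mathbb K:\Q]$.
For large $s$, this is less than $s\cdot2^{(1/2-\varepsilon)\ell(s)}$.
Hence $S$ omits more than $2^{(3/2-\varepsilon)\ell(s)}$ of the odd integers in $[3,s]$.
\end{proof}

\end{document}
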